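\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\hB}{\hat B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\def\Re{\operatorname{Re}}

\title{Cone singularities of degenerate K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

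\begin{document}

\begin{abstract}
We study Yau's degenerate complex Monge-Amp\`ere equation, whose volume form vanishes to order $2\beta-2>0$ along a divisor. For every $\beta>1$ and in every dimension, we prove that the solution has a cone singularity of angle $2\pi\beta$ along an open subset of the divisor which carries all of its mass. Near this set the potential is $C^{2,\alpha}$, and it is smooth when $\beta$ is an integer. The set is dense when $\beta<2$. It is the whole divisor when the divisor is smooth, the Einstein constant is nonpositive and $\beta$ is close to $1$, but not in general.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\om)$ be a compact K\"ahler manifold of dimension $n\geq2$. In his paper on the Calabi conjecture, Yau \cite{Y} also solved the complex Monge-Amp\`ere equation for volume forms which vanish along a divisor. The solution has bounded complex Hessian and is smooth away from the divisor. Zheng \cite{Z} recovered this estimate by an integration method and extended it, under additional hypotheses, to the scalar curvature equation. He regards the solutions as metrics with cone angle greater than $2\pi$. These estimates justify the name only at the level of the volume form. They leave open whether the metric has a cone singularity at even one point of the divisor. In this article, we determine the structure of the metric at almost every such point.

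We first introduce the equation. Let $D=\{s=0\}$ be a reduced divisor, possibly singular, and let $|s|$ be the norm of $s$ for a smooth Hermitian metric. Given $\beta>1$, $\lambda\in\mathbb R$ and $f\in C^\infty(X)$, the \textbf{degenerate Monge-Amp\`ere equation} is
\begin{equation}\label{MA}
\om_\vphi^n=(\om+\ddb\vphi)^n=|s|^{2\beta-2}e^{f-\lambda\vphi}\om^n .
\end{equation}
Following \cite{Z}, an $\om$-psh solution is \textbf{admissible} if $\tr_\om\om_\vphi$ is bounded and $\vphi$ is smooth on $X\setminus D$. Yau's theorem gives such a solution when $\lambda<0$, and when $\lambda=0$ and the total volumes agree. For suitable $[\om]$ and $f$, \eqref{MA} is the \textbf{degenerate K\"ahler-Einstein equation}
\[
\Ric(\om_\vphi)=\lambda\om_\vphi+2\pi(1-\beta)[D].
\]

On $\C\times\C^{n-1}$, with coordinates $(z,w)$, the flat cone of angle $2\pi\beta$ is $\om_\beta=\ddb u_\beta$. Its potential, distance function (up to equivalence) and dilations are
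\[
u_\beta=\beta^{-2}|z|^{2\beta}+|w|^2,\qquad d=\max\{|z|^\beta,|w|\},\qquad \Lambda_r(z,w)=(r^{1/\beta}z,rw).
\]

\begin{defn}
A smooth point $x$ of $D$ is a \textbf{cone point} if there are holomorphic coordinates $(z,w)$ centred at $x$, with $D=\{z=0\}$, and a local potential $u$ of $\om_\vphi$ such that $u=u_\beta+o(d^2)$. We write $\cR$ for the set of cone points.
\end{defn}

\begin{thm}\label{main}
Let $\vphi$ be an admissible solution of \eqref{MA}, for any $\beta>1$ and $\lambda\in\mathbb R$.
\begin{enumerate}
\item The set $\cR$ is open in $D$ and has full mass:
\[
\int_\cR(\om_\vphi|_D)^{n-1}=\int_D\om^{n-1}.
\]
If $\beta<2$, then $\cR$ is dense in $D$.
\item For some $\alpha>0$, the potential $\vphi$ is $C^{2,\alpha}$ on a neighbourhood of $\cR$ in $X$. Along $\cR$, the form $\om_\vphi$ restricts to a K\"ahler form and has a one-dimensional kernel transverse to $D$. At each cone point the coordinates can be chosen so that, as $r\to0$,
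\[
r^{-2}\Lambda_r^*\om_\vphi=\om_\beta+O(r^\alpha)\quad\text{locally uniformly on }\{z\neq0\}.
\]
\item If $\beta$ is an integer, then $\vphi$ is $C^\infty$ on a neighbourhood of $\cR$ in $X$.
\end{enumerate}
\end{thm}

For angles close to $2\pi$ there are no exceptional points.

\begin{thm}\label{small}
Suppose that $D$ is smooth. Let the data $(\om,f,\lambda)$ depend continuously on $\beta\in[1,2]$ in $C^\infty$, where either $\lambda<0$, or $\lambda\equiv0$ and the total volumes agree. Then $\cR=D$ for all $\beta>1$ sufficiently close to $1$.
\end{thm}

The equality $\cR=D$ can fail, even for a degenerate K\"ahler-Einstein metric with $D$ a smooth plane cubic and $\beta=2$; see Example \ref{example}.

\begin{rem}
For $0<\beta<1$ the behaviour along $D$ is well understood \cite{Do,JMR,GP,YZ}, and the metric is uniformly equivalent to $\om_\beta$ in every adapted chart. For $\beta>1$ the Ricci current is unbounded below, and the chart has to depend on the point. Indeed, Remark \ref{split} gives examples with $\cR=D$ for which $D$ cannot be covered by charts in which the metric is uniformly equivalent to $\om_\beta$.
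\end{rem}

\begin{rem}
On Riemann surfaces, the local structure at a large cone angle is classical, and the difficulties are global; see \cite{MP}. For the real Monge-Amp\`ere equation in the plane, regularity across a line of degeneracy was obtained by Guan \cite{Gu} and Daskalopoulos-Savin \cite{DS}. Their tools, the partial Legendre transform and convex sections, are not available here. We know of no earlier result on the cone structure for general data when $n\geq2$ and $\beta>1$. We do not treat the degenerate scalar curvature equation of \cite{Z} beyond the K\"ahler-Einstein case.
\end{rem}

The main difficulty is to find, through a typical point of $D$, the correct axis $\{w=0\}$. This is a holomorphic disc along which $\om_\vphi$ is almost null. The analogous discs for the homogeneous Monge-Amp\`ere equation need not exist for $C^{1,\alpha}$ solutions \cite{Du}.

Our construction has six steps. The first is an integral inequality with a logarithmic weight, of the same nature as the convexity of the $K$-energy \cite{BB}. The second uses the theory of Cheeger-Colding to show that small energy makes the fibration $(z,w)\mapsto z$ almost flat. The third shows that most trajectories of symplectic parallel transport meet only almost flat points. In the fourth, we sweep out a disc from such a trajectory. Its monodromy is controlled by starting in the region where the equation has been smoothed and moving outwards. In the fifth step, we prove that the potential is uniformly close to $u_\beta$ around this disc. The last step counts the mass.

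These steps occupy Section \ref{generic}, and the theorems are deduced in Section \ref{applications}. Sections \ref{holder} and \ref{higher} show that closeness to $u_\beta$ at one scale implies regularity. They adapt the perturbation methods of Caffarelli \cite{Ca} and Savin \cite{Sa} to the degenerate model.

Finally, the exponent in \eqref{lowermass} below reaches the order of vanishing seen in Example \ref{example} exactly when $\beta=3/2$. This suggests the following question.

\begin{ques}
If $D$ is smooth and $1<\beta<3/2$, is every point of $D$ a cone point?
\end{ques}

\section{The degenerate Monge-Amp\`ere problem}

Throughout, $k=\beta-1$, $m=n-1$, $\det u=\det(u_{i\bar j})$ and $Q_r=\{d<r\}$. We write $dz$ and $dw$ for Lebesgue measure when they occur under an integral sign.

\subsection{The flatness criterion}
In a chart with $D=\{z=0\}$, a local potential of $\om_\vphi$ satisfies
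\begin{equation}\label{local}
\det u=|z|^{2k}e^G,\qquad G=G_0-\lambda u,
\end{equation}
with $G_0$ smooth. Since $\vphi$ has bounded Laplacian, $G$ is Lipschitz. The rescaled potential $r^{-2}u\circ\Lambda_r$ solves the same equation with $G\circ\Lambda_r$ in place of $G$. The next theorem is proved in Section \ref{holder}.

\begin{thm}[Flatness criterion]\label{flat}
For each $\beta_0\geq1$ there is $\delta_*>0$ with the following property. Let $\beta>1$ and $\beta\in[\beta_0,\beta_0+\delta_*]$. Let $u$ be a continuous psh solution of $\det u=|z|^{2k}e^G$ in $Q_1$ with
\[
\|u-u_\beta\|_{L^\infty}+\|G\|_{C^{0,1}}\leq\delta_*.
\]
Then every point of $D\cap Q_{1/2}$ is a cone point. Near the origin, the conclusions of Theorem \ref{main}(2) hold.
\end{thm}

At a cone point, $r^{-2}u\circ\Lambda_r\to u_\beta$ uniformly. Hence $G(0)=0$, and the criterion applies for small $r$. So $\cR$ is open, and Theorem \ref{main}(2) follows from Theorem \ref{flat}.

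\subsection{Approximation}
The function $F=f-\lambda\vphi$ is $C^1$ and has bounded complex Hessian. Local convolution gives smooth functions $F_\eps$ with $|F_\eps-F|\leq C\eps$ and $|dF_\eps|+|\ddb F_\eps|\leq C$. Put $S_\eps=|s|^2+\eps^2$, and let $\om_\eps=\om+\ddb\vphi_\eps$ solve
\[
\om_\eps^n=S_\eps^ke^{F_\eps+c_\eps}\om^n,
\]
where $c_\eps$ is the normalising constant.

\begin{lem}\label{approx}
After adding a constant to $\vphi_\eps$, there are $C$ and $\kappa\in(0,1]$, independent of $\eps$, such that
\[
\om_\eps\leq C\om,\qquad\|\vphi_\eps-\vphi\|_\infty\leq C\eps^\kappa,\qquad -CS_\eps^{-1}\om\leq\Ric(\om_\eps)\leq C\om .
\]
\end{lem}

\begin{proof}
We have $-C\om\leq\ddb\log S_\eps\leq CS_\eps^{-1}\om$; see \cite[Section 2.3]{Z}. This gives the Ricci bounds, and makes Yau's Laplacian estimate \cite{Y} uniform in $\eps$. The densities of $\om_\eps^n$ and $\om_\vphi^n$ are uniformly bounded and differ by a power of $\eps$. Ko{\l}odziej's stability theorem \cite{Ko} then bounds $\|\vphi_\eps-\vphi\|_\infty$ by a power of $\eps$.
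\end{proof}

It follows that the measure $\mu=(\om_\vphi|_D)^m$ on the smooth locus of $D$ is the weak limit of $(\om_\eps|_D)^m$. It has bounded density, and its total mass is $\int_D\om^m$.

\subsection{Horizontal lifts}
Fix a chart $\{|z|<1/2,\ |w|<4\}$ with $D=\{z=0\}$. Let $g$ be the metric $\om_\eps$, with potential $u^\eps$, and put $V_a=\p/\p w_a$. We set
\[
H=(g_{a\bar b})_{1\leq a,b\leq m},\qquad\theta=\det H,\qquad\sigma=(|z|^2+\eps^2)^{1/2},\qquad r=\sigma^\beta .
\]
The \textbf{horizontal lift} of $\p_z$ is the field $K=\p_z+\eta^aV_a$ orthogonal to all $V_a$. Thus
\[
g=|K|^2|dz|^2+|dw-\eta\,dz|_H^2,\qquad|K|^2=\det g/\theta .
\]
Since $\det g$ is comparable to $\sigma^{2k}$, Lemma \ref{approx} gives
\begin{equation}\label{basic}
C^{-1}\sigma^{2k}\om\leq g\leq C\om,\qquad\theta|\eta|^2\leq C,\qquad|\Ric|_g\leq Cr^{-2}.
\end{equation}
Because $\om_\eps$ is closed, parallel transport along horizontal lifts preserves its restriction to the fibres of $z$. In particular, it preserves the measures $\theta\,dw$.

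We denote by $\hB(y,A)$ the balls of the conformal metric $\hat g=r^{-2}g$. By \eqref{basic}, $\hat g\geq C^{-1}\sigma^{-2}\om$. So on $\hB(y,A)$ the function $\sigma$ is comparable to $\sigma(y)$, and this ball has Euclidean diameter at most $C_A\sigma(y)$. The Bishop-Gromov inequality, applied along chains of balls, gives
\begin{equation}\label{volume}
\vol_g\hB(y,A)\leq C_Ar(y)^{2n}
\end{equation}
when $\sigma(y)$ is small. For later use we also record that
\begin{equation}\label{speed}
|K|_{\hat g}\leq C\theta^{-1/2}\sigma^{-1},\qquad|V_a|_{\hat g}\leq Cr^{-1}.
\end{equation}

\section{Flatness at generic points of the divisor}\label{generic}

Let $B_t$ be the ball $\{|w|<t\}$, which we also regard as a subset of $D$. We prove the following theorem.

\begin{thm}\label{fullmass}
We have $\mu(B_1\setminus\cR)=0$.
\end{thm}

\subsection{Step 1: integral inequality}
The \textbf{energy density} is $\mathsf e=\sum_a|\nabla V_a|^2_g$.

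\begin{prop}[Integral inequality]\label{energy}
There is $C$, independent of $\eps$, such that
\[
\int_{|z|\leq1/4,\ |w|\leq3}\log\frac1\sigma\,\bigl(\mathsf e\,d\!\vol_g+|K\theta|^2\,dz\,dw\bigr)\leq C.
\]
\end{prop}

\begin{proof}
Apply the Bochner formula to the holomorphic tensors $V_a$ and $V_1\wedge\dots\wedge V_m$. Since $\Ric\leq C\om$ and $\theta H^{-1}\leq C$, we obtain
\begin{equation}\label{bochner}
\Delta_g\tr H\geq\mathsf e-C,\qquad\Delta_g\theta\geq|\nabla\theta|^2/\theta-C.
\end{equation}
Moreover, $|\nabla\theta|^2\geq|K\theta|^2/|K|^2$, so that $\theta^{-1}|\nabla\theta|^2\det g\geq|K\theta|^2$.

Let $\chi\geq0$ be a cutoff function in the chart, equal to $1$ on the domain of integration. The cofactor matrix of $g$ is bounded, and its $z\bar z$ entry is $\theta$. Since $\log\sigma$ is subharmonic in $z$, it follows that
\[
\det g\cdot\Delta_g\Bigl(\chi\log\frac1\sigma\Bigr)\leq\frac C\sigma ,
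\]
and the right side has bounded integral. Multiply \eqref{bochner} by $\chi\log(1/\sigma)$ and integrate by parts. The result follows, because $\tr H$ and $\theta$ are bounded and nonnegative.
\end{proof}

\subsection{Step 2: flat points}
For large $M$, we call $y$ an \textbf{$M$-flat point} if $\theta(y)\geq e^{-M}$ and
\begin{equation}\label{Mflat}
|H-H(y)|+\sigma|\nabla_w\eta|+\sigma^2r^{-1}|\bar K\eta|\leq e^{-2M}\quad\text{on }\hB(y,e^{2M}).
\end{equation}
Here the norms are Euclidean, and $\nabla_w$ contains both the $w$ and $\bar w$ derivatives. On this ball we then have $\theta\geq e^{-M}/2$.

\begin{prop}[Small energy implies flatness]\label{smallenergy}
For every $M$ there is $A_M$ such that a point $y$ with $|w(y)|\leq5/2$ is $M$-flat whenever
\[
\theta(y)\geq e^{-M},\qquad\sigma(y)\leq A_M^{-1},\qquad\int_{\hB(y,A_M)}r^{2-2n}\mathsf e\,d\!\vol_g\leq A_M^{-1}.
\]
\end{prop}

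We use the following local facts from \cite{An,CC0,CC1,CC2}. Let $Y$ be a noncollapsed limit of manifolds with bounded Ricci curvature. Volumes converge. The regular set of $Y$ is open, connected and of full measure, and the convergence over it is $C^{1,\alpha}$. Tangent cones are metric cones and are limits of the same kind. If $Y$ has a singular point, then some iterated tangent cone is $\mathbb R^l\times C(\Sigma)$, where $\Sigma$ is a closed connected smooth manifold of positive dimension and $C(\Sigma)$ is not Euclidean.

\begin{proof}
Suppose that the statement fails for some $M$, along a sequence $y_j$, $\eps_j$ with $A_M$ replaced by $j$. We write $\sigma_j=\sigma(y_j)$ and $r_j=r(y_j)$.

\emph{Noncollapsing.} Let $B=B_g(y_j,c_0r_j)$, with $c_0$ so small that $|z-z(y_j)|\leq\sigma_j/2$ on $2B$. Suppose that $z$ omits a value $z_0$ on $B$, where $|z_0-z(y_j)|=t\sigma_j$ and $t<1/4$. Then $\log(\sigma_j/|z-z_0|)$ is a positive harmonic function on $B$. Since $|dz|_g^2=\theta/\det g$, the Cheng-Yau gradient estimate \cite{CY} gives
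\[
\theta(y_j)^{1/2}\leq Ct\log(1/t).
\]
So $z(B)$ contains a disc of radius $c\sigma_j$, where $c=c(M)>0$. Over each point of this disc, $2B$ contains a vertical Euclidean ball of radius $cr_j$, because $H\leq C$. Hence
\[
\vol_g(2B)\geq c\,\sigma_j^{2k}\sigma_j^2r_j^{2m}=c\,r_j^{2n}.
\]

\emph{The limit.} Pass to a limit of the balls $\hB(y_j,A)$, with the metrics $r_j^{-2}g$, for every $A$. Their union $Y$ is locally a noncollapsed limit with bounded Ricci curvature. On its regular set, the function $Z=z/\sigma_j$ and the bounded holomorphic fields $r_jV_a$ converge, with their first derivatives. The limit fields $V_a$ are parallel, because the energy tends to zero. So $H$ converges to a constant matrix $H_\infty$.

By \eqref{bochner} and the mean value inequality \cite{LS}, $\theta(y_j)$ is at most a constant times the average of $\theta$ over $B$, plus $o(1)$. Therefore $\det H_\infty>0$. The functions $\sigma_j^{-2k}\det g$ converge to a smooth positive function of $Z$, since the balls shrink to a point of $D$.

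The $(1,0)$-forms $g(\cdot,\bar V_a)$ are parallel in the limit, so they are locally exact. Thus the regular set has local holomorphic coordinates $(Z,W)$ in which
\begin{equation}\label{product}
g_\infty=a(Z)|dZ|^2+|dW|^2_{H_\infty},\qquad V_a=\p/\p W_a,\qquad K=\p_Z,
\end{equation}
where $a$ is smooth and positive.

\emph{The limit has no singular points.} By \eqref{product}, the regular set has locally bounded curvature, and the frame $(V_a,K)$ has locally bounded covariant derivative, also near the singular set. So the regular part of every iterated tangent cone is flat and has a parallel frame. If the cone is $\mathbb R^l\times C(\Sigma)$ with $\Sigma$ smooth, then $\Sigma$ is a spherical space form or a circle of length at most $2\pi$. As the holonomy is trivial, $C(\Sigma)$ is Euclidean. Hence $Y$ is smooth.

The convergence is therefore $C^{1,\alpha}$ on compact subsets of $Y$, and $\sigma_jK$ converges to $\p_Z$ in $C^1$. The brackets $[V_a,K]$, $[\bar V_a,K]$ and $[\bar K,K]$ have components $V_a\eta$, $\bar V_a\eta$ and $\bar K\eta$. In the limit they vanish, by \eqref{product}. This gives \eqref{Mflat} for large $j$, a contradiction.
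\end{proof}

\subsection{Step 3: good trajectories}
Fix an integer $N$ with $N\kappa>2\beta$. From now on, $\rho$ is a small radius and
\[
\eps=\rho^N .
\]
For $(\vartheta,w_1)\in S^1\times B_2$, let $y(t)$ be the horizontal lift of $t\mapsto te^{i\vartheta}$ with $y(\rho)=(\rho e^{i\vartheta},w_1)$. We call it a \textbf{trajectory}, and give the set of trajectories the measure
\[
d\nu=\frac1{2\pi}\,\theta(\rho e^{i\vartheta},w_1)\,dw_1\,d\vartheta .
\]
A trajectory is \textbf{good} if it is defined on $[\eps,\rho]$ and consists there of $M$-flat points. Otherwise it is \textbf{bad}.

\begin{prop}\label{good}
For fixed $M$ and small $\rho$, the bad trajectories have measure at most
\[
\frac CM+\frac{C_M}{\log(1/\rho)}.
\]
\end{prop}

\begin{proof}
Follow each trajectory inwards until $t=\eps$ or $\theta=e^{-M}$. By \eqref{basic} it moves at most $Ce^{M/2}\rho$, so it stays in the chart. Parallel transport is injective and preserves $\theta\,dw$. So the $\nu$-integral of the total variation of $\log\theta$ along these paths is at most
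\[
C\int_{\eps<|z|<\rho}\frac{|K\theta|}{|z|}\,dz\,dw\leq C\Bigl(\int_\eps^\rho\frac{dt}{t\log(1/t)}\Bigr)^{1/2}=C(\log N)^{1/2},
\]
by Cauchy-Schwarz and Proposition \ref{energy}. The trajectories with $\theta(y(\rho))\leq e^{-M/2}$ have measure at most $Ce^{-M/2}$. Hence, outside a set of measure $C/M$, we have $\theta\geq e^{-M}$ on all of $[\eps,\rho]$.

Let $E$ be the set of points $y$ with $\eps\leq|z|\leq\rho$, $|w|\leq5/2$ and
\[
\int_{\hB(y,A_M+1)}r^{2-2n}\mathsf e\,d\!\vol_g>A_M^{-1}.
\]
On $E$ we have $|z|^{-2}\theta\,dz\,dw\leq Cr^{-2}d\!\vol_g$. Fubini's theorem, \eqref{volume} and Proposition \ref{energy} give
\[
\int_E\frac{\theta\,dz\,dw}{|z|^2}\leq C_M\int_{\sigma\leq C_M\rho,\ |w|\leq3}\mathsf e\,d\!\vol_g\leq\frac{C_M}{\log(1/\rho)}.
\]
Suppose that a trajectory with $\theta\geq e^{-M}$ contains a point which is not $M$-flat. By Proposition \ref{smallenergy} and \eqref{speed}, it lies in $E$ during an interval of $\log t$ of length at least $c(M)>0$. Using again the invariance of $\theta\,dw$, these trajectories have measure at most $C_M/\log(1/\rho)$.
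\end{proof}

We now let $M=M(\rho)\leq\log\log(1/\rho)$ tend to infinity so slowly that the measure $\zeta(\rho)$ of the bad trajectories tends to zero. We put $\tau=e^{-2M}$. In the remaining steps, constants are independent of $\rho$ and $M$.

\subsection{Step 4: almost horizontal discs}

\begin{prop}\label{disc}
Let $y(t)$ be a good trajectory. There is a Lipschitz map $\xi:\{|z|\leq\rho\}\to\C^m$ whose graph contains the trajectory and on whose graph
\begin{equation}\label{horizontal}
\theta\geq e^{-M}/2,\qquad|\p_z\xi-\eta|+|\p_{\bar z}\xi|\leq C\tau\sigma^k .
\end{equation}
If $\theta(y(\rho))\geq c$, then on the graph we also have
\begin{equation}\label{area}
|K|^2\leq C_c\bigl(|z|^{2k}+e^{-M}\rho^{2k}\bigr).
\end{equation}
\end{prop}

\begin{proof}
We may take $\vartheta=0$. By \eqref{speed}, the trajectory extends to $t=0$ inside $\hB(y(\eps),Ce^{M/2})$. For $0<t\leq\rho$, let $\ell_t(\psi)$, $0\leq\psi\leq2\pi$, be the horizontal lift of the circle $te^{i\psi}$ starting at $y(t)$. It stays within $\hat g$-distance $Ce^{M/2}$ of the $M$-flat point $y(\max\{t,\eps\})$. So \eqref{Mflat} is available along and around all these curves.

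Let $J$ be the difference between $\p_t\ell_t$ and the horizontal lift of its projection. It is a vertical vector, and $J=0$ at $\psi=0$. Its variational equation has a linear term of size $t|\nabla_w\eta|$ and a curvature term of size $t|\bar K\eta|$. Hence
\[
|\p_\psi J|\leq C\tau|J|+C\tau\sigma^k,\qquad\text{so that}\qquad|J|\leq C\tau\sigma^k .
\]
The monodromy is $T(t)=w(\ell_t(2\pi))-w(y(t))$. We have $T(0)=0$, and $T'$ is the sum of $J|_{\psi=2\pi}$ and the difference of the values of $\eta$ at the two ends of $\ell_t$. As long as $|T|\leq r$, this gives
\[
|T'|\leq C\tau\sigma^k+C\tau|T|/\sigma .
\]
Since $(t\sigma^k)'\geq\sigma^k$ and $\tau$ is small, comparison yields $|T|\leq2C\tau t\sigma^k$ on $[0,\rho]$. Then $|T'|\leq2C\tau\sigma^k$ as well. The map
\[
\xi(te^{i\psi})=w(\ell_t(\psi))-\frac\psi{2\pi}T(t)
\]
is single valued. The bounds on $J$, $T$, $T'$ and $\nabla_w\eta$ give \eqref{horizontal}.

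Now suppose that $\theta(y(\rho))\geq c$. The part of the graph over $|z|\geq e^{-M/k}\rho$ lies within $\hat g$-distance $Ce^{M/2}(1+M/k)\leq e^{2M}$ of $y(\rho)$. So $\theta\geq c/2$ there. On the remaining part,
\[
|K|^2\leq Ce^M\sigma^{2k}\leq Ce^{-M}\rho^{2k}.
\]
This proves \eqref{area}.
\end{proof}

\subsection{Step 5: convergence of the potentials}
Fix $c>0$. A good trajectory is \textbf{central} if it has the following two properties. First, $w_1\in B_1$ and $\theta(y(\rho))\geq c$. Second, in the fibre of $y(\rho)$, the endpoints of bad trajectories within Euclidean distance $2\rho^\beta$ of $y(\rho)$ have $\theta\,dw$-measure at most $\zeta^{1/2}\rho^{2m\beta}$. By Fubini's theorem and Markov's inequality,
\begin{equation}\label{central}
\nu(\text{trajectories with }w_1\in B_1\text{ which are not central})\leq Cc+C\zeta^{1/2}.
\end{equation}

\begin{prop}\label{conepoints}
There is $c'>0$, depending on $c$, such that the following holds for small $\rho$. For every central trajectory, all points of $D$ within distance $c'\rho^\beta$ of $(0,w(y(\eps)))$ are cone points.
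\end{prop}

\begin{proof}
Take any sequence of central trajectories with $\rho\to0$. We pass to subsequences freely.

\emph{The coordinates.} Subtracting from $\xi$ the Cauchy transform of $\p_{\bar z}\xi$ gives a holomorphic map $\gamma$ on $\{|z|<\rho\}$. Put
\[
Z=\frac z\rho,\qquad W=\frac{w-\gamma(z)}{\rho^\beta},\qquad U=\rho^{-2\beta}u^\eps,\qquad\Xi=\frac{\xi-\gamma}{\rho^\beta}.
\]
By \eqref{horizontal} and the Calder\'on-Zygmund inequality, $\Xi\to0$ in $W^{1,p}$ of the unit disc for every $p<\infty$, and hence uniformly. In the new coordinates, $H$ is unchanged and $\eta$ becomes $\tilde\eta=\rho^{-k}(\eta-\gamma')$.

\emph{Convergence of the metrics.} Any compact subset of $\{0<|Z|<1\}\times\C^m$ is eventually contained in $\hB(y(\rho),e^{2M})$, by \eqref{speed}. On such a set, $H$ converges uniformly to a constant matrix $H_\infty\leq C$ with $\det H_\infty\geq c$. Also $\tilde\eta=\p_Z\Xi+o(1)$, by \eqref{Mflat} and \eqref{horizontal}. Therefore
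\begin{equation}\label{hessian}
\ddb U\longrightarrow\ddb U_\infty,\qquad U_\infty=b|Z|^{2\beta}+|W|^2_{H_\infty},
\end{equation}
in $L^p_{\rm loc}$ away from $\{Z=0\}$. Here $b$ is a constant bounded above and below in terms of $c$.

We claim that no mass concentrates on $\{Z=0\}$. By \eqref{horizontal} and \eqref{area}, the density of the pullback of $\ddb U$ to the graph of $\Xi$ has absolute value at most $C|Z|^{2k}+o(1)$. Compare the part of this graph over $|Z|<t$ with the disc $\{|Z|<t,\ W=W_0\}$. By Stokes' theorem, their areas differ by an integral over the cylinder which joins their boundaries by vertical segments. For bounded $W_0$, the integrand is at most $C(|d\Xi|+|\tilde\eta|)$. Its average over $t\in[\delta,2\delta]$ therefore tends to zero. Hence
\[
\limsup\int_{|Z|<\delta}U_{Z\bar Z}(Z,W_0)\,dZ\leq C\delta^{2\beta},
\]
uniformly for bounded $W_0$. Since $H\leq C$, the convergence \eqref{hessian} holds in $L^1_{\rm loc}$ across $\{Z=0\}$.

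After subtracting pluriharmonic functions, we may thus assume that $U\to U_\infty$ in $L^1$ on $\{|Z|<3/4,\ |W|<5\}$. The functions $U$ are psh, so they are locally uniformly bounded above. Away from $\{Z=0\}$ they converge locally uniformly, by \eqref{hessian}.

\emph{Uniform convergence.} On each fibre, $0\leq\Delta_WU\leq C$. Harnack's inequality gives
\begin{equation}\label{harnack}
\sup_{|W|\leq3}\bigl(|U|+|\nabla_WU|\bigr)(Z,\cdot)\leq C\bigl(1+|U(Z,W')|\bigr)
\end{equation}
for $|Z|\leq1/2$ and any $|W'|\leq3$.

Fix $|W_0|\leq1$. Since the trajectories are central, there are good trajectories ending in the same fibres at points with $W\to W_0$. At these endpoints $\theta\geq c/2$. Let $\xi'$ be the maps given by Proposition \ref{disc}, and put $\Xi'=\rho^{-\beta}(\xi'-\gamma)$. By \eqref{Mflat}, \eqref{horizontal} and Gronwall's inequality, $\Xi'-\Xi\to W_0$ uniformly on $|Z|=1$. As $\p_{\bar Z}(\Xi'-\Xi)\to0$ uniformly, it follows that $\Xi'\to W_0$ uniformly on the disc.

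Consider $v(Z)=U(Z,\Xi'(Z))$. The form $\p v$ differs from the pullback of $\p U$ by at most $C|\nabla_WU|\,|\p_{\bar Z}\Xi'|$. The pullback of $\ddb U$ is bounded, by \eqref{horizontal} and \eqref{area}. With \eqref{harnack}, we obtain
\[
\Delta v=v_0+\operatorname{div}v_1,\qquad|v_0|\leq C,\qquad|v_1|\leq C\tau(1+|v|)
\]
on $|Z|\leq1/2$. On the boundary circle, $v$ is bounded. The $W^{1,p}$ estimate for the Dirichlet problem gives $\sup|v|\leq C+C\tau\sup|v|$. So $v$ is uniformly bounded, and then uniformly H\"older continuous in the interior. Away from $Z=0$ it converges to $U_\infty(\cdot,W_0)$. Hence it converges uniformly on $|Z|\leq1/4$.

Now \eqref{harnack} bounds $\nabla_WU$. Since $W_0$ was arbitrary, $U\to U_\infty$ uniformly on $\{|Z|\leq1/4,\ |W|\leq1\}$.

\emph{Conclusion.} We have $\rho^{-2\beta}|u-u^\eps|\leq C\rho^{N\kappa-2\beta}\to0$. So the rescalings of $u$ itself converge uniformly to $U_\infty$. They solve an equation of the form \eqref{local}. Its function $G$ converges to a constant in $C^{0,1}$, because $\gamma$ has oscillation at most $Ce^{M/2}\rho\to0$. A linear change of variables and a dilation, both controlled by $c$, turn $U_\infty$ into $u_\beta$ on $Q_1$. The limiting constant is then zero.

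Theorem \ref{flat} now shows that the points of $D$ within distance $2c'\rho^\beta$ of $\gamma(0)$ are cone points, where $c'$ depends only on $c$ and the fixed data. Finally,
\[
|\gamma(0)-w(y(\eps))|\leq Ce^{M/2}\eps+o(\rho^\beta)=o(\rho^\beta).\qedhere
\]
\end{proof}

\subsection{Step 6: counting the mass}

\begin{proof}[Proof of Theorem \ref{fullmass}]
Write $\mu_z=\theta(z,w)\,dw$, with Lebesgue measure normalised so that $\mu_0\to\mu$. As $\rho\to0$, the measures $\mu_z$ with $|z|=\rho$ converge weakly to $\mu$, with uniformly bounded densities. By \eqref{central}, there is an angle $\vartheta$ for which the endpoints of central trajectories have $\mu_{\rho e^{i\vartheta}}$-measure at least $\mu(B_1)-Cc-o(1)$.

Let $E\subset B_{1+o(1)}$ be the set of the corresponding points $w(y(\eps))$. By invariance, it has the same measure for $\mu_{\eps e^{i\vartheta}}$. Choose $0\leq\chi\leq1$ which equals $1$ on $E$, is supported within distance $c'\rho^\beta$ of $E$, and satisfies $|\nabla^2\chi|\leq C_c\rho^{-2\beta}$. Proposition \ref{conepoints} shows that $\chi$ is supported in $\cR$. Integration by parts gives
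\[
\Bigl|\int\chi\,(d\mu_{\eps e^{i\vartheta}}-d\mu)\Bigr|\leq C_c\rho^{-2\beta}\|u^\eps(\eps e^{i\vartheta},\cdot)-u(0,\cdot)\|_\infty\leq C_c\rho^{N\kappa-2\beta}.
\]
Letting $\rho\to0$, we get $\mu(\cR\cap B_1)\geq\mu(B_1)-Cc$. Since $c>0$ is arbitrary, the theorem follows.
\end{proof}

\section{Cone singularities along the divisor}\label{applications}

\subsection{Full mass and density}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We have seen that $\cR$ is open, and it has full mass by Theorem \ref{fullmass}. For density, it suffices to show that $\mu$ charges every ball when $k<1$.

Let $B\subset B_1$ be a ball of small radius $R$. Let $\chi(w)$ be a cutoff function in $B$ which equals $1$ on $\frac12B$ and has $|\nabla\chi|\leq C/R$. Put $I(z)=\int\chi^2\theta(z,w)\,dw$. The invariance of $\theta\,dw$ and \eqref{basic} give
\[
|\nabla I|\leq C\int\chi|\nabla\chi|\,\theta|\eta|\,dw\leq CR^{m-1}I^{1/2}.
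\]
Also $\theta\geq\det g/g_{z\bar z}\geq c|z|^{2k}$. Therefore
\[
I(0)^{1/2}\geq c|z|^kR^m-C|z|R^{m-1}.
\]
Take $|z|^{1-k}$ to be a small multiple of $R$, and let $\eps\to0$. This gives
\begin{equation}\label{lowermass}
\mu(B)\geq cR^{2m}R^{2k/(1-k)}>0.\qedhere
\end{equation}
\end{proof}

\subsection{Angles close to $2\pi$}

\begin{proof}[Proof of Theorem \ref{small}]
Yau's estimates are uniform for $\beta\in[1,2]$, and the solution for $\beta=1$ is unique, up to a constant if $\lambda=0$. So, as $\beta\to1$, the normalised solutions converge in $C^1$ to a smooth K\"ahler potential.

At $x\in D$, choose coordinates with $D=\{z=0\}$ in which a potential of the limit metric is $|z|^2+|w|^2$ up to third order. Fix a small $r$. For $\beta$ close to $1$, the rescaled potential $r^{-2}u\circ\Lambda_r$ satisfies the hypothesis of Theorem \ref{flat} with $\beta_0=1$. Thus a fixed neighbourhood of $x$ in $D$ consists of cone points. We conclude by compactness of $D$.
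\end{proof}

\begin{rem}\label{split}
Suppose that $D$ is smooth and is covered by charts, with $D=\{z=0\}$, in which $\om_\vphi$ is uniformly equivalent to $\om_\beta$. If $\cR=D$, the kernel of $\om_\vphi$ along $D$ is then spanned by $\p_z$ in each chart. So the normal sequence of $D$ splits holomorphically. By Van de Ven's theorem \cite{VdV}, this is impossible for a smooth hypersurface of degree at least $2$ in $\mathbb P^n$. Theorem \ref{small}, with $\lambda=0$, nevertheless gives $\cR=D$ for these divisors when $\beta$ is close to $1$.
\end{rem}

\subsection{Exceptional points}

\begin{exam}\label{example}
Consider the finite map $\pi:\mathbb P^2\to\mathbb P^2$ given by
\[
\pi[x_0:x_1:x_2]=[x_0^2+4x_1x_2:x_1^2+4x_0x_2:x_2^2+4x_0x_1].
\]
Its ramification divisor is the smooth cubic
\[
D=\{17x_0x_1x_2=4(x_0^3+x_1^3+x_2^3)\}.
\]
So $\pi^*\om_{FS}$ is an admissible degenerate K\"ahler-Einstein metric with $\beta=2$. At $[1:2:2]\in D$, the kernel of $d\pi$ is spanned by $(0,1,-1)$. This vector is tangent to $D$, by the symmetry $x_1\leftrightarrow x_2$. Hence $\pi^*\om_{FS}|_D$ vanishes there, to second order, and this point is not a cone point.

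Composing $\pi$ with elements of $PGL_3(\C)$ gives a continuous family of such metrics, with the same class, divisor and angle, although the pair $(\mathbb P^2,D)$ has finitely many automorphisms. So, as on Riemann surfaces, admissible solutions are not unique modulo automorphisms. This may be compared with the uniqueness question in the introduction of \cite{Z}.
\end{exam}

\section{$C^{2,\alpha}$-estimate}\label{holder}

In this section we prove Theorem \ref{flat}. The \textbf{weighted degree} is defined by giving $z,\bar z$ degree $1/\beta$ and $w,\bar w$ degree $1$.

\subsection{Estimate away from the divisor}

\begin{lem}\label{savin}
Let $u$ be a continuous psh solution of $\det u=e^G$ on the unit ball of $\C^n$. If $\delta=\|u-|y|^2\|_\infty+\|G\|_{C^{0,1}}$ is small, then $\|u-|y|^2\|_{C^{2,1/2}}\leq C\delta$ on the ball of radius $1/2$.
\end{lem}

\begin{proof}
For $G=0$ this is Savin's theorem \cite{Sa}; see also \cite{W}. Schauder estimates then give the same bound in $C^3$. The general case follows by the iteration of \cite{Ca}. Normalise $G(y_0)=0$, and fix a small $q$. Suppose that $|u-P_l|\leq C\delta q^{5l/2}$ on $B(y_0,q^l)$, where $P_l$ is a quadratic polynomial close to $|y|^2$ with $\det P_l=1$. The solution of $\det v=1$ on this ball with boundary values $u$ satisfies $|u-v|\leq C'\delta q^{3l}$, by the comparison principle \cite{BT}. By the case $G=0$, its second order Taylor polynomial at $y_0$ serves as $P_{l+1}$.
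\end{proof}

Away from $D$, the local coordinate $z^\beta/\beta$ turns $u_\beta$ into $|y|^2$. So Lemma \ref{savin} applies there to solutions of \eqref{local} close to $u_\beta$.

\subsection{The linear equation}
The linearisation of \eqref{local} at $u_\beta$ is
\[
L=\p_z\p_{\bar z}+|z|^{2k}\sum_a\p_{w_a}\p_{\bar w_a}.
\]
The next lemma is standard; compare \cite{Do}.

\begin{lem}\label{linear}
Let $\beta\geq1$. Suppose that $Lv=0$ and $|v|\leq1$ in $Q_1\setminus D$. Then $v$ extends continuously to $Q_1$. For every $N$, there is a linear combination $p$ of the monomials $z^j|z|^{2\beta l}w^a\bar w^b$ and their conjugates, of weighted degree less than $N$, such that
\[
Lp=0,\qquad|v-p|\leq C_Nd^N\quad\text{on }Q_{1/2}.
\]
The coefficients of $p$ are bounded by $C_N$.
\end{lem}

\begin{proof}
Up to a factor, $L$ is the Laplacian of $\om_\beta$, which is bi-Lipschitz to Euclidean space through $z\mapsto|z|^kz$. A logarithmic cutoff shows that $v$ is a weak solution across $D$. By De Giorgi's theorem and difference quotients, $v$ and all its derivatives in $w,\bar w$ are locally bounded and continuous.

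On each $z$-disc we have $v_{z\bar z}=-|z|^{2k}\sum_av_{w_a\bar w_a}$. Suppose that all these derivatives have expansions in $z^j|z|^{2\beta l}$ and their conjugates, modulo $O(|z|^t)$. Subtract the explicit primitives of the terms on the right. What remains is a harmonic polynomial in $z$ plus $O(|z|^{t+1})$. The same applies to each derivative of $v$. By induction we obtain expansions of every order, whose coefficients are smooth in $w$. Taylor expansion in $w$ gives $p$, and each homogeneous part of $p$ is annihilated by $L$.
\end{proof}

\subsection{Compactness up to the divisor}

\begin{lem}\label{compact}
Let $\beta_j\to\beta\geq1$, with $\beta_j>1$ and $k_j=\beta_j-1$. Let $u_j$ and $P_j$ be continuous psh functions on $Q_1$ with
\[
\det u_j=|z|^{2k_j}e^{G_j},\qquad\det P_j=|z|^{2k_j}e^{G_j'}.
\]
Assume that $\|P_j-u_{\beta_j}\|_{C^2}\to0$ and $\|G_j\|_{C^{0,1}}\to0$, and that
\[
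\|u_j-P_j\|_\infty\leq\delta_j\to0,\qquad\|G_j-G_j'\|_\infty=o(\delta_j).
\]
Then a subsequence of $v_j=(u_j-P_j)/\delta_j$ converges uniformly on $Q_{1/2}$ to a function $v$ as in Lemma \ref{linear}.
\end{lem}

\begin{proof}
By Lemma \ref{savin}, $u_j\to u_\beta$ in $C^2$ on compact sets away from $D$. There $v_j$ solves a linear equation whose coefficients converge to those of $L$, and whose right side tends to zero. By $W^{2,p}$ estimates, a subsequence converges locally uniformly on $Q_1\setminus D$ to a solution $v$.

It remains to control $v_j$ near $D$. Fix $|w_0|\leq1/2$, and put
\[
b_j=P_j-2\Re(\bar w_0\cdot w)+|w_0|^2-(n+1)|z|^{2\beta_j}.
\]
Then $b_j$ converges uniformly to $|w-w_0|^2-b|z|^{2\beta}$, where $0<b<n+1$. For small $|t|$, a Schur complement computation gives
\[
\det(P_j+tb_j)=\det P_j\cdot\bigl(1+t\,(n-(n+1)\beta_j^2+o(1))+O(t^2)\bigr).
\]
The tangential block remains positive, so $P_j+tb_j$ is psh. Since $n-(n+1)\beta_j^2\leq-1$, for fixed $A>0$ and large $j$ we get
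\[
\det(P_j+A\delta_jb_j)\leq\det u_j\leq\det(P_j-A\delta_jb_j).
\]

Let $h<1/4$, and let $\Omega=\{|z|^\beta<h^2,\ |w-w_0|<h\}$. Take $A=3h^{-2}$. Let $o_h$ be the oscillation of $v$ on $\overline\Omega$, and put $e_h=o_h+4(n+1)h^2$. For large $j$ we have
\[
|v_j-v(0,w_0)|\leq Ab_j+e_h\quad\text{on }\p\Omega .
\]
On the face $|w-w_0|=h$ this follows from $|v_j|,|v|\leq1$. On the face $|z|^\beta=h^2$ it follows from the convergence $v_j\to v$. By the comparison principle, the inequality holds in $\Omega$. At $w=w_0$ it gives
\[
|v_j(z,w_0)-v(0,w_0)|\leq e_h+o(1)\quad\text{for }|z|^\beta\leq h^2 .
\]
All of this is uniform in $w_0$, and $e_h\to0$ as $h\to0$.
\end{proof}

\subsection{Improvement of flatness}
Let $\mathcal G$ be the group of maps
\[
T(z,w)=\Bigl(az,\ Aw+\sum_{1\leq j\leq\beta}c_jz^j\Bigr),\qquad a>0,\quad a^\beta|\det A|=1 .
\]
They preserve $D$ and the measure $|z|^{2k}dz\,dw$. They also preserve the space $\mathcal P$ of real parts of holomorphic polynomials of weighted degree at most $2$.

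\begin{prop}\label{improve}
Given $\beta_0\geq1$, there are positive constants $q,\alpha,\delta_0,C$, with $2q^{1/\beta_0}<q^\alpha$, such that the following holds for $\beta>1$ in $[\beta_0,\beta_0+\delta_0]$. Let $u$ be as in Theorem \ref{flat}, with
\[
\|u-u_\beta\|_\infty\leq\delta\leq\delta_0,\qquad G(0)=0,\qquad\Lip G\leq\delta_0\delta .
\]
Then there are $T\in\mathcal G$ and $p\in\mathcal P$, with $|T-\mathrm{id}|+|p|\leq C\delta$, such that
\[
|u\circ T-p-u_\beta|\leq\delta q^{2+\alpha}\quad\text{on }Q_q .
\]
\end{prop}

\begin{proof}
Choose $\alpha<1/\beta_0$ such that, for $\beta=\beta_0$, no monomial in Lemma \ref{linear} has degree in $(2,2+2\alpha)$. Suppose that the statement fails along a sequence with $\delta_0\to0$. Apply Lemma \ref{compact} with $P_j=u_{\beta_j}$. Up to an element of $\mathcal P$ and an error $Cd^{2+2\alpha}$, the limit $v$ equals
\[
2\Re\sum_{1\leq j\leq\beta_0}z^jc_j\cdot\bar w+\langle Bw,w\rangle-\beta_0^{-2}(\tr B)|z|^{2\beta_0},
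\]
where $B$ is Hermitian. This is the first order variation of $u_{\beta_0}$ along a curve in $\mathcal G$. Composing with the inverse curve removes it, up to an error $o(\delta_j)$. So suitable $T$ and $p$ give the bound $\delta_j(Cq^{2+2\alpha}+o(1))$ on $Q_q$. If $q$ was chosen small, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
\emph{Expansion at a point.} Suppose first that $u$ satisfies the hypothesis of Proposition \ref{improve}. Then so does $q^{-2}(u\circ T-p)\circ\Lambda_q$, with $q^\alpha\delta$ in place of $\delta$, after decreasing $\delta_0$ if necessary. Iteration gives $T_l$ and $p_l$ with $|T_l-\mathrm{id}|+|p_l|\leq C\delta q^{\alpha l}$.

In the original variables, these are $\Lambda_{q^l}T_l\Lambda_{q^{-l}}$ and $q^{2l}p_l\circ\Lambda_{q^{-l}}$. Their coefficients obey the same bound, since $z^j$ has degree at most $1$ and $p_l$ has degree at most $2$. So the compositions and the sums converge. On $Q_{q^l}$, the tails change the potential by $O(\delta q^{(2+\alpha)l})$. We obtain $S\in\mathcal G$ and $p\in\mathcal P$ with $u\circ S-p=u_\beta+O(\delta d^{2+\alpha})$.

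Now let $x=(0,w_0)$ with $|w_0|\leq1/2$. After a translation, the subtraction of an affine function, a fixed dilation and a rescaling of $z$ which makes $G(x)=0$, the argument applies at $x$. Thus
\begin{equation}\label{expansion}
u=P_x+O(d_x^{2+\alpha}),\qquad P_x=p_x+b_x|z|^{2\beta}+|A_x(w-\gamma_x(z))|^2,
\end{equation}
uniformly in $x$, where $d_x=|z|^\beta+|w-\gamma_x(z)|$. Here $p_x$ is a pluriharmonic polynomial, and $\gamma_x$ is a polynomial of degree at most $\beta$ with $\gamma_x(0)=w_0$. The parameters lie within $C\delta_*$ of those of the translated model. So $x$ is a cone point. Lemma \ref{savin}, applied to the dilations of $u$, gives the convergence to $\om_\beta$ at the rate $r^\alpha$.

\emph{The axes cover a neighbourhood of the origin.} The polynomial $\gamma_x$ is determined by \eqref{expansion}. Indeed, let $cz^j$ be the lowest term of the difference of two choices. Rescale $z$ by $t$ and $w-\gamma_x(z)$ by $t^j$, divide $u$ by $t^{2j}$, and let $t\to0$. The limits of $\p_z\p_{\bar w}u$ obtained from the two expansions agree only if $c=0$.

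Since \eqref{expansion} is uniform, uniqueness implies that $\gamma_x$ is continuous in $x$. By Brouwer's theorem, every point $y=(z,w)$ near the origin satisfies $w=\gamma_x(z)$ for some $x$. We then have $|y-x|\leq C|z|$.

\emph{H\"older continuity.} We have $d_x(y)\leq C|y-x|$, and the $P_x$ are bounded in $C^{2,\alpha'}$ for some $0<\alpha'\leq\alpha$. So \eqref{expansion} shows that $x\mapsto\ddb P_x(x)$ is H\"older continuous on $D$. Let $y$ lie on the axis of $x$. Lemma \ref{savin} at the scale $|z|^\beta$ gives
\[
|\ddb u(y)-\ddb P_x(x)|\leq C|z|^{\alpha'}.
\]
It also bounds the $C^{2,1/2}$ norm of $u$ on the Euclidean ball $B(y,c|z|^\beta)$ by a fixed power of $1/|z|$.

For two points at distance $t$, use the second bound if $|z|$ is larger than a small power of $t$, and the first bound otherwise. This shows that $\ddb u$ is H\"older continuous. By Schauder's estimate, $u$ is $C^{2,\alpha''}$ for some $\alpha''>0$. Finally, $\ddb u(x)=\ddb P_x(x)$ is positive on $T_xD$, and its kernel is the tangent line of the axis.
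\end{proof}

\section{Higher order estimates for integer cone angles}\label{higher}

We now assume that $\beta\geq2$ is an integer, and prove Theorem \ref{main}(3). We regard the right side of \eqref{local} as a smooth function $G(y,u)=G_0(y)-\lambda u$. Fix $N>2$ with $\beta N\notin\mathbb Z$, and an integer $M\geq\beta N+2\beta$.

\subsection{Formal solutions}
Let $\mathcal C$ be the space of real polynomials in $z,\bar z,w,\bar w$ of weighted degree less than $N$ which contain no monomial divisible by $z\bar z$. For small $c\in\mathcal C$, we look for
\[
P[c,G]=|w|^2+c+\sum_{i,j\geq1,\ i+j\leq M}P_{ij}(w,\bar w)\,z^i\bar z^j
\]
such that, with $H=(P_{a\bar b})$,
\begin{equation}\label{formal}
P_{z\bar z}-H^{a\bar b}P_{z\bar b}P_{a\bar z}-\frac{|z|^{2k}e^{G(y,P)}}{\det H}=O(|z|^{M-1}).
\end{equation}
The coefficient of $z^{i-1}\bar z^{j-1}$ in \eqref{formal} expresses $P_{ij}$ through the terms of lower order in $z,\bar z$. So $P[c,G]$ exists, is unique, and depends smoothly on $(c,G)$. The construction commutes with the dilations, and $P[0,0]=u_\beta$.

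Every polynomial $p$ of weighted degree less than $N$ with $Lp=0$ is the derivative of $P[\,\cdot\,,0]$ at $0$, in the direction of the part of $p$ lying in $\mathcal C$. Conversely, all these derivatives are such polynomials, by the choice of $M$. Hence the error
\[
\mathcal E[c,G]=\log\bigl(|z|^{-2k}\det P\bigr)-G(y,P)
\]
satisfies
\begin{equation}\label{error}
|\mathcal E[c,G]|\leq C\bigl(|c|^2+\|G\|\bigr)|z|^{M-1-2k}\leq C\bigl(|c|^2+\|G\|\bigr)d^N\quad\text{on }Q_1 .
\end{equation}
Here $\|G\|=|\lambda|+\|G_0\|_{C^J}$, with $J$ large depending on $M$. In particular, $P[c,G]$ is psh when $c$ and $G$ are small. Since the derivative in $c$ is injective, we also have, for small $c$,
\begin{equation}\label{immersion}
|c|\leq C\bigl(\|P[c,G]-u_\beta\|_{L^\infty(Q_1)}+\|G\|\bigr).
\end{equation}

\begin{lem}\label{step}
There are $q,\delta_1,C>0$ with the following property. Let $u$ be a psh solution of \eqref{local} in $Q_1$. Suppose that $\delta+|c|+\|G\|+\Lip G(\cdot,u)\leq\delta_1$, and that
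\[
|u-P[c,G]|\leq\delta,\qquad|\mathcal E[c,G]|\leq\delta_1\delta\quad\text{on }Q_1 .
\]
Then $|u-P[c+c',G]|\leq\delta q^N$ on $Q_q$, for some $c'\in\mathcal C$ with $|c'|\leq C\delta$.
\end{lem}

\begin{proof}
Suppose that this fails along a sequence with $\delta_1\to0$. Lemma \ref{compact} applies, since $|G(y,u)-G(y,P)|\leq|\lambda|\delta=o(\delta)$. Because $\beta N\notin\mathbb Z$, Lemma \ref{linear} gives a polynomial $p$ of degree less than $N$ such that the limit is $p+O(d^{N'})$, for a fixed $N'>N$. Let $c'$ be $\delta$ times the part of $p$ in $\mathcal C$. Then
\[
P[c+c',G]-P[c,G]=\delta p+o(\delta).
\]
So the new error on $Q_q$ is at most $\delta(Cq^{N'}+o(1))$. For small $q$, this is a contradiction.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $x$ vary in a small neighbourhood of a cone point in $D$. All estimates below are uniform in $x$. We use the coordinates of \eqref{expansion}, so that $u=u_\beta+O(d^{2+\alpha})$. Let $u_l=q^{-2l}u\circ\Lambda_{q^l}$, and let $G_l$ be the corresponding right side. Fix a small $\delta$. After a preliminary dilation, we may assume that
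\[
\|u_l-u_\beta\|_{L^\infty(Q_1)}+\|G_l\|+\Lip G_l(\cdot,u_l)\leq\delta^2\quad\text{for all }l\geq0 .
\]

We construct $c_l\in\mathcal C$, starting with $c_0=0$, such that
\[
|u_l-P[c_l,G_l]|\leq\delta q^{(N-2)l}\quad\text{on }Q_1 .
\]
Given $c_l$, let $c_l'$ be provided by Lemma \ref{step}, and put $c_{l+1}=q^{-2}(c_l+c_l')\circ\Lambda_q$. We check that the lemma applies at every step. By \eqref{immersion} and induction, $|c_l|\leq C\delta$ with $C$ independent of $l$.

In the original variables, the data are $\tilde c_l=q^{2l}c_l\circ\Lambda_{q^{-l}}$. Each coefficient of $\tilde c_{l+1}-\tilde c_l$ of degree $e<N$ is $O(\delta q^{(N-e)l})$. So $|\tilde c_l|\leq C\delta$, and $\tilde c_l$ converges to some $\tilde c$. By \eqref{error} and dilation,
\[
|\mathcal E[c_l,G_l]|\leq C\delta^2q^{Nl}\leq\delta_1\,\delta q^{(N-2)l},
\]
as required. Summing the tails, we find a smooth function $P=P[\tilde c,G]$, with uniformly bounded derivatives, such that
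\[
|u-P|\leq Cd^N .
\]

Let $y\notin D$ lie on the axis of $x$, and put $r=|z(y)|^\beta$. Dilate by $\Lambda_r$. On a fixed ball around the image of $y$, the rescalings of $u$ and $P$ are uniformly smooth and strictly psh, by Lemma \ref{savin} and Schauder estimates. Their difference is $O(r^{N-2})$. It solves a linear elliptic equation whose right side is $O(r^N)$ with all derivatives. Scaling back gives
\[
|\nabla^j(u-P)|(y)\leq C_jr^{N-j}.
\]
The axes cover a neighbourhood of the cone point. So all derivatives of $u$ of order less than $N$ are bounded near it on $X\setminus D$. Since $D$ has real codimension $2$, $u$ extends as a function of class $C^j$ for every $j<N-1$. As $N$ is arbitrary and $\cR$ is open, $\vphi$ is smooth near $\cR$.
\end{proof}

\end{document}
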